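\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\newtheorem{emp}[prop]{}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oDelta}{\overline{\Delta}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\wt}{wt}
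\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}

\title[Boundedness over cyclic quotients]{Log Fano cone singularities have bounded degree over cyclic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every K-semistable log Fano cone singularity with rational coefficients admits an equivariant dominant morphism of bounded degree to a cyclic quotient singularity of comparable volume. The bounds depend only on the dimension and the denominators of the coefficients, and no lower bound on the volume is assumed. For singularities of bounded Gorenstein index, we determine the whole Hilbert function of the minimizing valuation up to a uniform factor, and compare the local volume with a product of log canonical thresholds. These results follow from a version of Minkowski's second theorem for varieties of Fano type.
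\end{abstract}

\maketitle

\section{Introduction}

The minimizer of the normalized volume \cite{Li18} degenerates a klt singularity to a K-semistable log Fano cone with the same local volume \cite{XZ25}. Xu and Zhuang \cite{XZ24} proved that these cones are bounded once one fixes the dimension, a finite set of coefficients and a positive lower bound for the volume. Their theorem has since been extended to more general coefficients \cite{HLQ24} and to Fano fibration germs \cite{FFG26}; see \cite{XZ26} for a survey. All of these results concern volumes bounded away from zero.

This paper addresses the complementary question: what does a K-semistable cone look like when its volume is arbitrarily small? Cyclic quotients $\bA^n/\mu_m$ are the obvious source of small volumes. They are not the only examples, as one sees from the hypersurfaces $x^3+y^3+z^3=t^m$. Our main theorem says that, up to a morphism of bounded degree, weighted cyclic quotients nevertheless account for all cones.

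We write $\vol(\xi)$ for the volume of the valuation $\wt_\xi$, and $\Theta(X,\Delta;\xi)\in(0,1]$ for the volume ratio, which equals $1$ exactly for K-semistable cones. See Section \ref{s:prelim} for the definitions.

\begin{thm}\label{thm:cyclic}
Let $n,r$ be positive integers and let $\theta>0$. There is a constant $C=C(n,r,\theta)$ with the following property. Let $x\in(X,\Delta;\xi)$ be an $n$-dimensional polarized log Fano cone singularity such that $r\Delta$ is integral and $\Theta(X,\Delta;\xi)\ge\theta$. Then there are a diagonal action of a cyclic group $\mu_m$ on $\bA^n$ and a torus-equivariant dominant morphism
\[
\varphi\colon (X;\xi)\to(\bA^n/\mu_m;\xi'),
\]
where $\xi'=\varphi_*\xi$ is a toric Reeb vector, such that
\[
\deg\varphi\ \le\ \frac{\vol(\xi)}{\vol(\xi')}\ \le\ C .
\]
\end{thm}

The cyclic group comes from the index one cover. When the index is bounded we can say much more. Write $X=\Spec(R)$, and let $R_{\le\lambda}$ be the span of the homogeneous functions of weight at most $\lambda$. For $1\le i\le n$, the $i$-th \emph{successive weight} $w_i$ is the least $\lambda$ such that $R_{\le\lambda}$ contains $i$ algebraically independent functions.

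\begin{thm}\label{thm:cone}
Let $n,r$ be positive integers and let $\theta>0$. There is a constant $C=C(n,r,\theta)$ such that the following hold for every $n$-dimensional polarized log Fano cone singularity $x\in(X=\Spec(R),\Delta;\xi)$ with $r(K_X+\Delta)$ Cartier and $\Theta(X,\Delta;\xi)\ge\theta$.
\begin{enumerate}
\item $1\le \vol(\xi)\cdot w_1\cdots w_n\le C$.
\item For every $\lambda>0$,
\[
C^{-1}\prod_{i=1}^n\max\Big\{1,\frac{\lambda}{w_i}\Big\}\le\dim R_{\le\lambda}\le C\prod_{i=1}^n\max\Big\{1,\frac{\lambda}{w_i}\Big\}.
\]
\item $R_{\le Cw_n}$ generates the function field of $X$.
\end{enumerate}
\end{thm}

Thus a Gorenstein K-semistable Fano cone has, at every scale, the Hilbert function of a weighted polynomial ring, up to a factor depending only on $n$. In particular it satisfies a doubling inequality $\dim R_{\le2\lambda}\le C(n)\dim R_{\le\lambda}$. Neither hypothesis of Theorem \ref{thm:cone} can be dropped, see Example \ref{ex:sharp}.

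Through the stable degeneration we obtain a statement about singularities without a torus action.

\begin{thm}\label{thm:local}
Let $n,r$ be positive integers. There is a constant $C=C(n,r)$ such that the following hold for every $n$-dimensional klt singularity $x\in(X,\Delta)$ with $r(K_X+\Delta)$ Cartier.
\begin{enumerate}
\item There are $f_1,\dots,f_n\in\fm_x$, whose initial forms with respect to the minimizing valuation are algebraically independent, such that
\[
C^{-1}\,\hvol(x,X,\Delta)\le\prod_{i=1}^n\lct_x(X,\Delta;f_i)\le C\,\hvol(x,X,\Delta).
\]
\item Every $\fm_x$-primary ideal $\fa$ satisfies
\[
\lct(X,\Delta;\fa)^n\cdot\ell(\cO_{X,x}/\fa)\ge C^{-1}\,\hvol(x,X,\Delta).
\]
\end{enumerate}
\end{thm}

At a smooth point, (2) holds with a sharp constant by \cite{dFEM04}. With the multiplicity of $\fa$ in place of its colength, the inequality is due to Liu \cite{Liu18}, and normalized colengths of sufficiently deep ideals were studied in \cite{BL21}. Passing from multiplicity to colength by Lech's inequality loses the factor $\mathrm{mult}_xX$, which is unbounded in our setting.

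All three theorems are derived from a global result. Let $D$ be an effective big $\bQ$-Cartier $\bQ$-divisor on a normal projective variety $V$ of dimension $d$. Set
\[
\cL(\lambda):=H^0(V,\lfloor\lambda D\rfloor)\subseteq\bk(V),
\]
and let $\lambda_i$ be the least $\lambda$ such that $\cL(\lambda)$ contains $i$ algebraically independent functions. For a prime divisor $E$ over $V$, put $T_D(E):=\sup\{\ord_EG\mid 0\le G\sim_\bQ D\}$.

\begin{thm}\label{thm:global}
Let $d$ be a positive integer and let $\varepsilon>0$. There is a constant $C=C(d,\varepsilon)$ with the following property. Let $(V,\Delta)$ be a projective klt pair of dimension $d$ with $-(K_V+\Delta)$ nef and big, and let $D$ be an effective, nef and big $\bQ$-divisor on $V$. Assume that
\begin{enumerate}
\item[(a)] every component of $D$ has coefficient at least $\varepsilon$ in $\Delta$, and
\item[(b)] $\ord_ED\ge\varepsilon\, T_D(E)$ for every prime divisor $E$ over $V$ with $A_{V,\Delta}(E)<\varepsilon$.
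\end{enumerate}
Then:
\begin{enumerate}
\item $1\le\vol(D)\cdot\lambda_1\cdots\lambda_d\le C$;
\item $C^{-1}\le\dim\cL(\lambda)/\prod_i\max\{1,\lambda/\lambda_i\}\le C$ for every $\lambda>0$;
\item $\cL(C\lambda_d)$ generates the field $\bk(V)$.
\end{enumerate}
\end{thm}

There is no bound on the coefficients of $D$ or on the minimal log discrepancy of $V$. If $V$ is toric and $D$ is given by a rational polytope symmetric about the origin, then the $\lambda_i$ are the successive minima of the polytope. In this case (1) is Minkowski's second theorem without the value of the constant, and (2) is the corresponding lattice point estimate (cf.\ \cite{Hen02}). In general, (b) plays the role of symmetry. Ambro and Ito \cite{AI20} proved a different analogue of Minkowski's theorem, whose minima measure vanishing orders of $\bQ$-divisors at a point. Our minima concern actual sections, and the problem is to produce them.

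We also obtain a version of Jiang's theorem \cite{Jia20} that is uniform as the volume tends to zero.

\begin{cor}\label{cor:fano}
Let $d$ be a positive integer and let $\alpha_0>0$. There are $N=N(d)$ and $C=C(d,\alpha_0)$ such that, for every $d$-dimensional klt Fano variety $V$ with $\alpha(V)\ge\alpha_0$ and every positive multiple $m$ of $N$,
\[
h^0(V,-mK_V)\ge C^{-1}m^d(-K_V)^d .
\]
If moreover $m\ge C/(-K_V)^d$, then $|-mK_V|$ defines a birational map.
\end{cor}

The closest earlier results without a volume hypothesis produce a single function with log canonical threshold bounded below. For bounded index this follows from Birkar's theorem on complements \cite{Bir19}, and for $\varepsilon$-lc singularities it is proved in \cite{OAI26}. Our theorems find all $n$ functions, each at its correct scale. We note their limits as well. The morphism $\varphi$ is not asserted to be finite, so Theorem \ref{thm:cyclic} does not replace the biregular statement of \cite{XZ24} when the volume is bounded below. The constants are not explicit, and we make no claim about the ACC conjecture for minimal log discrepancies.

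\begin{emp}[Strategy of the proof]
As in \cite{XZ24}, we compactify the cone by a divisor $V_\infty$. The bound on the index and the bound on $\Theta$ together give condition (b) for $D=V_\infty$. So the main task is Theorem \ref{thm:global}.

The $\lambda_i$ can have very different sizes, and effective birationality on $V$ only detects the largest one. We therefore descend along a tower of Mori fiber spaces, in the spirit of Birkar's work \cite{Bir19,Bir23b}, from large scales to small ones. The divisor $D$ does not descend along such a tower. Instead we carry the whole family of functions
\[
v\longmapsto A_{V,\Delta}(v)+s\cdot v(D),\qquad s\ge0,
\]
and push it forward by the canonical bundle formula. The resulting family is concave in $s$, which allows us to lower the scale without losing volume.

At each scale there is a dichotomy (Section \ref{ss:dichotomy}). If a certain adjoint divisor on the current base is big, then the function field of the base is generated by functions with poles of that order. Otherwise there is a Mori fiber space with bounded general fiber, and we pass to its base. The volume drops by only a bounded factor in this step, provided that the log discrepancies are bounded below at the current scale (Section \ref{ss:volume}). This fails on $V$ once the scale is much smaller than $\lambda_d$. However, (b) shows that it holds for all divisors that are nontrivial on the current base. A pointwise form of Birkar's theorem on singularities of Fano fibrations then transfers the bound to the base (Section \ref{ss:sing}).
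\end{emp}

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and conventions}

The ground field $\bk$ is algebraically closed of characteristic zero, and all divisors have rational coefficients. We use the terminology of \cite{KM98}. A \emph{contraction} is a projective surjective morphism of normal varieties with connected fibers. A pair is $\gamma$-lc if all prime divisors over it have log discrepancy at least $\gamma$.

A \emph{model} of a function field $\bK$ is a normal projective variety with function field $\bK$. Canonical divisors on different models are chosen compatibly. A \emph{divisorial valuation} is a positive rational multiple of some $\ord_E$. It is \emph{primitive} if it equals $\ord_E$, in which case we identify it with $E$. The restriction of a divisorial valuation to a subfield is divisorial or trivial \cite[Lemma 4.1]{BHJ17}. We say that $v$ \emph{lies over} $u$ if its restriction is a positive multiple of $u$. Given a contraction $Y\to Z$, a valuation of $\bk(Y)$ is \emph{horizontal} if it is trivial on $\bk(Z)$.

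\subsection{Local volumes and log Fano cones}

The local volume $\hvol(x,X,\Delta)$ of an $n$-dimensional klt singularity is the infimum of $\hvol_{X,\Delta}(v)=A_{X,\Delta}(v)^n\vol(v)$ over the valuations centered at $x$.

A polarized log Fano cone singularity $x\in(X=\Spec(R),\Delta;\xi)$ consists of a klt singularity, an effective action of a torus $\bT$ on $(X,\Delta)$ such that every orbit closure contains $x$, and a Reeb vector $\xi$. The latter is a real coweight that gives positive weight to every nonconstant homogeneous function. The associated valuation $\wt_\xi$ has volume
\[
\vol(\xi)=\lim_{\lambda\to\infty}\frac{n!}{\lambda^n}\dim R_{\le\lambda},
\]
and the volume ratio is $\Theta(X,\Delta;\xi)=\hvol(x,X,\Delta)/\hvol_{X,\Delta}(\wt_\xi)$. It is continuous in $\xi$.

\begin{thm}\label{thm:minimizer}
Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity. The function $\hvol_{X,\Delta}$ has a minimizer $v$, unique up to scaling, with the following properties.
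\begin{enumerate}
\item $($\cite{XZ25}, see \cite[Theorem 2.6]{XZ24}$)$ The singularity has a special degeneration to the K-semistable log Fano cone $(X_0=\Spec(\gr_v\cO_{X,x}),\Delta_0;\xi_v)$.
\item $($\cite[Lemma 3.4]{Zhu24}$)$ There is $c=c(n)>0$ such that $\lct_x(X,\Delta;f)\ge c\,A_{X,\Delta}(v)/v(f)$ for all nonzero $f\in\fm_x$.
\end{enumerate}
\end{thm}

\subsection{Orbifold cones}\label{ss:orbifold}

We recall some facts from \cite[Section 2.4]{XZ24}. Suppose that $n\ge2$ and that $\xi$ is a primitive integral coweight. Grade $R$ by $\xi$, and let $\oX=\mathrm{Proj}(R[z])$ with $\deg z=1$. Then $V_\infty=\oX\setminus X$ is an ample prime divisor, and
\begin{equation}\label{eq:sections}
H^0(\oX,\lfloor\lambda V_\infty\rfloor)=R_{\le\lambda},\qquad \vol(V_\infty)=\vol(\xi).
\end{equation}
If $\oDelta$ is the closure of $\Delta$, then $(\oX,\oDelta+V_\infty)$ is plt and $-(K_{\oX}+\oDelta+V_\infty)\sim_\bQ\beta V_\infty$ for some $\beta>0$. Adjunction gives a log Fano pair $(V_\infty,\Delta_\infty)$. By \cite[Lemma 2.12]{XZ24}, there is $c(n)>0$ with
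\begin{equation}\label{eq:alpha}
\alpha(V_\infty,\Delta_\infty)\ge c(n)\,\Theta(X,\Delta;\xi).
\end{equation}

\subsection{Boundedness results}

Besides the minimal model program \cite{BCHM}, the proof of Theorem \ref{thm:global} uses four theorems of Birkar.

\begin{thm}\label{thm:birkar}
Fix a positive integer $d$ and a real number $\gamma>0$. All varieties below have dimension at most $d$.
\begin{enumerate}
\item \cite[Theorem 1.1]{Bir21} The $\gamma$-lc Fano varieties form a bounded family.
\item \cite[Theorem 1.8]{Bir21} For every $\kappa$ there is $c=c(d,\gamma,\kappa)>0$ as follows. Let $(F,B)$ be a projective $\gamma$-lc pair, $A$ a very ample divisor with $A^{\dim F}\le\kappa$, and $G\ge0$ a $\bQ$-Cartier divisor. If $A-B$ and $A-G$ are pseudo-effective, then $(F,B+cG)$ is lc.
\item \cite[Theorem 1.1]{Bir23a} There is $m=m(d,\gamma)$ as follows. If $W$ is a projective $\gamma$-lc variety and $L$ is a nef and big integral Weil divisor with $L-K_W$ pseudo-effective, then $|mL|$ defines a birational map.
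\item \cite{Bir23b} There is $\delta=\delta(d,\gamma)>0$ as follows. Let $(Y,B)$ be a $\gamma$-lc pair and $Y\to Z$ a contraction such that $K_Y+B\sim_{\bQ,Z}0$ and $-K_Y$ is big over $Z$. Then the generalized pair $(Z,B_Z+M_Z)$ given by the canonical bundle formula is generalized $\delta$-lc.
\end{enumerate}
\end{thm}

\subsection{Discrepancy functions}

We will often change the model, so it is convenient to record a sub-pair by its log discrepancies.

\begin{defn}
A function $a$ on the divisorial valuations of $\bK$ is a \emph{nef discrepancy function} if $a=A_{W,B}$ for a model $W$ and a divisor $B$, not necessarily effective, such that $-(K_W+B)$ is $\bQ$-Cartier and nef. We then say that $a$ \emph{descends} to $W$, and set $\vol(a):=\vol(-(K_W+B))$. We call $a$ a \emph{Fano function} if moreover $a>0$ and $\vol(a)>0$. For any model $Y$ we write
\[
B_Y(a):=\sum_{E\subset Y}(1-a(E))E,\qquad N_Y(a):=-(K_Y+B_Y(a)).
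\]
\end{defn}

Convex combinations of Fano functions are Fano functions. If $a\ge a'$, then $N_Y(a)\ge N_Y(a')$ on every model. Hence, for Fano functions $a,a',a''$ on a field of transcendence degree $e$ and a rational number $0\le\rho\le1$,
\begin{equation}\label{eq:concave}
a\ge\rho a'+(1-\rho)a''\quad\Longrightarrow\quad\vol(a)\ge\rho^e\vol(a').
\end{equation}

\begin{lem}\label{lem:models}
Let $a$ be a Fano function that descends to $W$.
\begin{enumerate}
\item There is $0\le H\sim_\bQ N_W(a)$ such that $v(H)\le a(v)/2$ for all $v$.
\item Let $Y$ be a model with $B_Y(a)\ge0$, and let $\mathcal E$ be a finite set of exceptional prime divisors over $Y$ on which $a\le1$. Then there is a $\bQ$-factorial model $Y'\to Y$ extracting exactly $\mathcal E$. It is of Fano type, and $a\le A_{Y'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $N_W(a)$ is nef and big, there is $G\ge0$ such that $N_W(a)-\frac1kG$ is ample for all $k\gg0$. Let $H$ be the sum of $\frac1kG$ and a general member of this ample $\bQ$-linear system. For $k\gg0$ the sub-pair $(W,B_W(a)+2H)$ is sub-klt, which proves (1).

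For (2) we may assume that $W$ dominates $Y$. The pair $(Y,B_Y(a)+H_Y)$ is klt and Calabi--Yau, with log discrepancies $a(v)-v(H)\le a(v)$. So $Y'$ exists by \cite[Corollary 1.4.3]{BCHM}. It carries a klt Calabi--Yau pair with big boundary, so it is of Fano type. Finally, on a high model $\mu\colon W\to Y'$, the difference $A_{Y'}-a$ is given by the divisor $\mu^*B_{Y'}(a)+\mu^*N_{Y'}(a)-N_W(a)$. This is effective by the negativity lemma.
\end{proof}

Let $\pi\colon Y\to Z$ be a contraction of projective varieties. A nef discrepancy function $a$ on $\bk(Y)$ is \emph{adapted} to $\pi$ if the horizontal part of $B_Y(a)$ is effective and $a(v)>0$ for all horizontal $v$. If this holds and $\dim Z>0$, we define
\[
\pi_*a(u):=\inf\{a(v)\mid v|_{\bk(Z)}=u\}.
\]
For primitive $u$, this is the log canonical threshold of the fiber over the generic point of $u$, so the infimum is attained.

\begin{lem}\label{lem:push}
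Let $a$ be adapted to $\pi$, with $\dim Z>0$.
\begin{enumerate}
\item $\pi_*a$ is a nef discrepancy function.
\item Let $g\colon W\to Z'$ be a morphism birational to $\pi$ such that $a$ descends to $W$ and $\pi_*a$ descends to $Z'$. Let $P$ be a $\bQ$-Cartier divisor on $Z'$ and let $0\le G\sim_\bQ N_W(a)-g^*P$. Suppose that $c\in(0,1]\cap\bQ$ and $c\,v(G)<a(v)$ for all horizontal $v$. Then $N_{Z'}(\pi_*a)-cP$ is pseudo-effective.
\item If $a$ is a Fano function, then so is $\pi_*a$.
\end{enumerate}
\end{lem}

\begin{proof}
The data $(Y,B_Y(a)+N_Y(a))$ form a generalized sub-pair with trivial log canonical class and log discrepancy function $a$. Over the generic point of $Z$ it is a generalized klt pair. Its discriminant has coefficient $1-\pi_*a(u)$ along a prime divisor $u$. The canonical bundle formula \cite[Theorem 1.4]{Fil20} states that the moduli part of such a fibration is b-nef and $\bQ$-Cartier. This is (1).

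For (2), put $a'(v):=a(v)-c\,v(G+g^*P)$. Then $N_W(a')\sim_\bQ(1-c)N_W(a)$ is nef and $a'$ is adapted to $\pi$. Moreover $\pi_*a'(u)\le\pi_*a(u)-c\,u(P)$. Hence $N_{Z'}(\pi_*a)-cP\ge N_{Z'}(\pi_*a')$, and the right side is pseudo-effective by (1).

For (3), note that $\pi_*a>0$ because the infimum is attained. Bigness follows from (2), applied to a small ample divisor $P$ and a small $c$.
\end{proof}

\section{Minkowski's second theorem}\label{s:main}

In this section we prove Theorem \ref{thm:global}. We first control the singularities and the volume of $\pi_*a$, and then construct the tower.

\subsection{Singularities of the base}\label{ss:sing}

We need a form of Theorem \ref{thm:birkar}(4) that allows negative vertical coefficients and arbitrarily small horizontal log discrepancies. It reduces to a bound on multiplicities of fibers, by arguments of the kind used in \cite{Bir23b}.

\begin{lem}\label{lem:mult}
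Let $Y\to Z$ be a contraction, where $Y$ is $\bQ$-factorial, $\gamma$-lc, of dimension at most $d$ and of Fano type over $Z$. Let $U$ be a prime Cartier divisor on $Z$ whose pullback is $kE$ with $E$ prime. Then $k$ is bounded in terms of $d$ and $\gamma$.
\end{lem}

\begin{proof}
We may assume $\gamma\le\frac12$. We use induction on the relative dimension; if it is zero, then $k=1$. Otherwise a $K_Y$-MMP over $Z$ ends with a Mori fiber space $Y'\to Z_1$. It does not contract $E$, which is the whole preimage of $U$. Choose $B\sim_{\bQ,Z_1}-K_{Y'}$ general, so that $(Y',B)$ is $\gamma$-lc. By Theorem \ref{thm:birkar}(4), the induced generalized pair on $Z_1$ is generalized $\delta$-lc. The variety $Z_1$ is $\bQ$-factorial, hence $\delta$-lc, and it is of Fano type over $Z$ \cite[Lemma 2.8]{PS09}.

The pullback of $U$ to $Z_1$ is $k_1E_1$ with $E_1$ prime, and $k_1$ is bounded by induction. The discriminant has coefficient at least $1-k_1/k$ along $E_1$. Therefore $k\le k_1/\delta$.
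\end{proof}

\begin{prop}\label{prop:sing}
For a positive integer $d$ and $\gamma>0$ there is $\delta=\delta(d,\gamma)>0$ with the following property. Let $a$ be a Fano function adapted to $\pi\colon Y\to Z$, where $\dim Y\le d$, and let $u$ be a prime divisor over $Z$. If $a(v)\ge\gamma$ for every primitive $v$ lying over $u$, then $\pi_*a(u)\ge\delta$.
\end{prop}

\begin{proof}
We may assume that $\gamma\le1$ is rational. Take $H$ as in Lemma \ref{lem:models}(1) on a high model $W$, and put $B:=B_W(a)+H$. Then $K_W+B\sim_\bQ0$ and $a/2\le A_{W,B}\le a$. Replace $Z$ by a neighborhood of the generic point of $u$ on a smooth model where $u$ is a divisor $U$. We will shrink this neighborhood freely. We may assume that $g\colon W\to Z$ is a morphism, that $W$ is smooth, and that $B$, $g^*U$ and the divisors exceptional over $Y$ have simple normal crossings. We may also assume that each of their components dominates $Z$ or $U$.

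Let $t$ be the largest number such that all vertical coefficients of $B_t:=B+tg^*U$ are at most $1-\gamma/4$. Let $E$ be a component of $g^*U$ where equality holds, and let $k$ be its multiplicity. As $A_{W,B}(E)\ge\gamma/2$, we have $t\ge\gamma/(4k)$. The sub-pair $(W,B_t)$ is log smooth and sub-klt, and every primitive valuation over $u$ has log discrepancy at least $\gamma/4$ with respect to it. In particular $\pi_*a(u)\ge t$. It remains to bound $k$.

Let $\Sigma$ be the sum of the horizontal divisors exceptional over $Y$ and the components of $g^*U$ other than $E$. The negative part of $B_t$ is supported on $\Sigma$, since $a$ is adapted. So there is $S\ge0$ with support $\Sigma$ such that the coefficients of $\Gamma:=B_t+S$ lie in $[0,1)$ and are positive along $\Sigma$. On the generic fiber $\Supp\Gamma\supseteq\Supp H$, so $\Gamma$ is big over $Z$. By \cite{BCHM}, an MMP for $K_W+\Gamma\sim_\bQ S$ over $Z$ ends with a model $W_1$ on which the transform $S_1$ is semiample over $Z$. It only contracts components of $S$, so $E$ survives.

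On the generic fiber $S$ is exceptional over $Y$, and thus has Iitaka dimension zero. Hence $S_1$ is vertical and, after shrinking $Z$, a multiple of the pullback of $U$. Since it does not contain $E$, it is zero. Thus $(W_1,\Gamma_{W_1})$ is a klt Calabi--Yau pair over $Z$ that is crepant to $(W,B_t)$, and the pullback of $U$ to $W_1$ is $kE$.

Now extract the finitely many exceptional divisors with log discrepancy less than $\gamma/4$ with respect to this pair. None of them lies over $u$, so after shrinking $Z$ they are all horizontal. We obtain a $\bQ$-factorial $\gamma/4$-lc variety, of Fano type over $Z$, on which the pullback of $U$ is still $kE$. Lemma \ref{lem:mult} bounds $k$.
\end{proof}

\subsection{Volume of the base}\label{ss:volume}

If $Z$ is a point, we use the convention $\vol(\pi_*a)=1$.

\begin{prop}\label{prop:volume}
For a positive integer $d$ and $\gamma,\kappa>0$ there is $C=C(d,\gamma,\kappa)$ with the following property. Let $\pi\colon Y\to Z$ be a contraction of projective varieties, with $Y$ $\bQ$-factorial and $\dim Z<\dim Y\le d$. Suppose that a general fiber $F$ carries a very ample divisor $A$ with $A^{\dim F}\le\kappa$ and $A+K_F$ ample. Let $a$ be a Fano function adapted to $\pi$ such that $a(v)\ge\gamma$ for all primitive $v$. Then
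\[
\vol(a)\le C\,\vol(\pi_*a).
\]
\end{prop}

\begin{proof}
Let $\mu\colon W\to Y$ be a resolution to which $a$ descends. Put $N:=N_W(a)$, and let $F_W$ be a general fiber of $W\to Z$. Since $B_Y(a)|_F\ge0$,
\[
\vol(N|_{F_W})\le\vol(N_Y(a)|_F)\le\vol(-K_F)\le\kappa.
\]
This settles the case where $Z$ is a point. Assume from now on that $k:=\dim Z>0$, and let $e:=\dim Y$.

We first show that Lemma \ref{lem:push}(2) applies to every $P$ and $G$ with one constant $c=c(d,\gamma,\kappa)$. Take $H$ as in Lemma \ref{lem:models}(1), and let $B:=B_Y(a)+H_Y$. Then $(F,B|_F)$ is a $\gamma/2$-lc pair and $A-B|_F\sim_\bQ A+K_F$ is ample. Given $0\le G\sim_\bQ N-g^*P$ on any sufficiently high model, the divisor
\[
A-G_Y|_F\sim_\bQ A+K_F+B_Y(a)|_F
\]
is big. By Theorem \ref{thm:birkar}(2), there is a rational $c=c(d,\gamma,\kappa)\in(0,1]$ such that $(Y,B+2cG_Y)$ is lc over the generic point of $Z$. Over that point $G$ is nef, so $G\le\mu^*G_Y$ by the negativity lemma. Hence $2c\,v(G)\le A_{Y,B}(v)\le a(v)$ for all horizontal $v$, as required.

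Next we count sections as in \cite[Lemma 3.1]{Jia20}, but along many fibers at once. Let $Z'$ be a smooth model to which $\pi_*a$ descends, put $N':=N_{Z'}(\pi_*a)$, and assume that $g\colon W\to Z'$ is a morphism. Let $N''$ be the sum of $N'$ and a small ample divisor, and choose $m$ such that $M:=mN''$ is very ample. Let $\Sigma$ be the intersection of $k$ general members of $|M|$. It consists of $(M^k)$ reduced points, over which $g$ is smooth. The fibers have trivial normal bundle. So for a rational number $t>0$ and divisible $l$, vanishing to order $lt$ along $g^{-1}(\Sigma)$ imposes at most
\[
(M^k)\cdot\frac{(lt)^k}{k!}\cdot\frac{\kappa\, l^{e-k}}{(e-k)!}+o(l^e)
\]
conditions on $H^0(W,lN)$. Suppose that
\begin{equation}\label{eq:count}
\vol(a)>\binom ek\kappa\,t^k(M^k).
\end{equation}
Blow up $\Sigma$ and $g^{-1}(\Sigma)$, and let $E_\Sigma$ be the preimage of $\Sigma$ in the new base (so $E_\Sigma=\Sigma$ if $k=1$). We omit pullbacks along the blowups from the notation. By \eqref{eq:count}, $N-tg^*E_\Sigma$ is $\bQ$-linearly equivalent to an effective divisor. By the previous paragraph, $N'-ctE_\Sigma$ is pseudo-effective. Since $M-E_\Sigma$ is base point free,
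\[
0\le(N'-ctE_\Sigma)\cdot(M-E_\Sigma)^{k-1}\le\Big(\frac1m-ct\Big)(M^k).
\]
Thus \eqref{eq:count} fails for every $t>1/(cm)$. This gives $\vol(a)\le\binom ek\kappa c^{-k}\vol(N'')$, and we conclude by letting $N''$ tend to $N'$.
\end{proof}

\subsection{Functions or a Mori fiber space}\label{ss:dichotomy}

For the rest of this section, let $(V,\Delta)$ and $D$ be as in Theorem \ref{thm:global}. Decreasing $\varepsilon$, we may assume that $\varepsilon=1/q$ for an integer $q\ge4$. We replace $(V,\Delta)$ by a crepant $\bQ$-factorial model extracting the finitely many exceptional divisors with log discrepancy less than $\varepsilon$, and $D$ by its pullback. This preserves (a), (b) and the spaces $\cL(\lambda)$. So we may assume:
\begin{equation}\label{eq:onV}
\text{every prime divisor $E$ over $V$ with $A_{V,\Delta}(E)<\varepsilon$ lies on $V$.}
\end{equation}
All scales $s,t,\sigma$ below are rational. For $s\ge0$, the function
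\[
a_V^s(v):=A_{V,\Delta}(v)+s\cdot v(D)
\]
is a Fano function with $N_V(a_V^s)=-(K_V+\Delta)+sD$. Let $m$ be the integer given by Theorem \ref{thm:birkar}(3) for $\gamma=\frac14$, and put $C_0:=2mq$.

\begin{defn}\label{def:captured}
A subfield $\bk\subseteq\bK\subseteq\bk(V)$ is \emph{captured at scale} $s>0$ if
\begin{enumerate}
\item[(i)] $\bK$ is contained in the field generated by $\cL(C_0s)$, and
\item[(ii)] $a_V^s(v)\ge\varepsilon/4$ for every primitive $v$ that is nontrivial on $\bK$.
\end{enumerate}
\end{defn}

This property passes to subfields. If $\bK\ne\bk$, it fails for small $s$, because $\cL(\lambda)=\bk$ for small $\lambda$.

\begin{defn}\label{def:stage}
Let $\delta>0$. A \emph{$\delta$-stage} consists of a subfield $\bk\subsetneq\bK\subseteq\bk(V)$, a scale $\sigma$ at which $\bK$ is captured, and Fano functions $a^s$ on $\bK$ for $0\le s\le\sigma$, subject to the following conditions.
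\begin{enumerate}
\item[(S1)] For each $u$, the function $s\mapsto a^s(u)$ is nondecreasing and concave. Moreover $a^s(v|_\bK)\le a_V^s(v)$ whenever $v|_\bK$ is nontrivial.
\item[(S2)] Call a prime divisor $u$ \emph{admissible} if $a^0(u)\le1-\varepsilon$ or $a^\sigma(u)\le1$. Then $\bK$ has a model on which all prime divisors are admissible. Such a model is called admissible.
\item[(S3)] Let $0\le s\le\sigma$ and let $u$ be a primitive valuation of $\bK$. If $a_V^s(v)\ge\varepsilon/4$ for every primitive $v$ lying over $u$, then $a^s(u)\ge\delta$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:dichotomy}
Given a $\delta$-stage and $0<s\le\sigma$, at least one of the following holds.
\begin{enumerate}
\item $\bK$ is captured at scale $s/2$.
\item There are an admissible $\bQ$-factorial $\frac12$-lc model $Y$ of $\bK$ and a $K_Y$-Mori fiber space $\pi\colon Y\to Z$ such that $-3K_F-N_Y(a^s)|_F$ is big on a general fiber $F$.
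\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be a prime divisor on $V$ that is nontrivial on $\bK$. Write $\ord_E|_\bK=k_Eu_E$, with $u_E$ primitive and $k_E$ a positive integer. By (S1),
\begin{equation}\label{eq:restrict}
k_E\,a^t(u_E)\le A_{V,\Delta}(E)+t\ord_ED\qquad(0\le t\le\sigma).
\end{equation}
If $E\subseteq\Supp D$, then $a^0(u_E)\le1-\varepsilon$ by (a). Otherwise $a^\sigma(u_E)\le1$. So $u_E$ is admissible. By generic flatness, only finitely many $u_E$ are exceptional over a given model.

By (S2) and Lemma \ref{lem:models}(2), applied to $a^0$, there is an admissible $\bQ$-factorial model $Y_0$ of Fano type that contains every $u_E$ as a divisor. The divisor $L_0:=N_{Y_0}(a^s)$ is the pushforward of a nef and big divisor. Since $Y_0$ is a Mori dream space \cite[Corollary 1.3.2]{BCHM}, after a small modification we may assume that $L_0$ is big and semiample. Let $Y_1\to Y_0$ be a $\bQ$-factorial model extracting exactly the divisors with $A_{Y_0}<\frac12$. Then $Y_1$ is $\frac12$-lc, and it is admissible because $a^0\le A_{Y_0}$. Let $L$ be the pullback of $L_0$. By the negativity lemma, $N_{Y_1}(a^s)\le L$.

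Suppose that $K_{Y_1}+\frac12L$ is not big. Then $K_{Y_1}+\frac13L$ is not pseudo-effective. For general $L'\sim_\bQ L$, the pair $(Y_1,\frac13L')$ is $\frac12$-lc. An MMP for this pair ends with a Mori fiber space, which satisfies (2).

From now on suppose that $K_{Y_1}+\frac12L$ is big. We verify the two conditions of Definition \ref{def:captured} at scale $s/2$. Note the equality of divisors
\[
K_{Y_0}+L_0=\sum_{u\subset Y_0}(a^s(u)-1)\,u.
\]

\emph{Condition} (i). Let $\mu\colon W\to Y_1$ be a log resolution of $(Y_1,L)$, and let $\Gamma_0$ be half the reduced exceptional divisor. Define
\[
Q:=\tfrac1q\big\lceil q(K_W+\Gamma_0+\mu^*L)\big\rceil=K_W+\Gamma+\mu^*L.
\]
Here $\Gamma$ has simple normal crossing support and coefficients in $[0,\frac34]$. Since $Y_1$ is $\frac12$-lc, we have $Q\ge\mu^*(K_{Y_1}+L)$, so $Q$ is big. As $L$ is semiample, $Q$ is $\bQ$-linearly equivalent to the log canonical divisor of a $\frac14$-lc pair. Let $W'$ be a $\bQ$-factorial minimal model of this pair, and let $Q'$ be the transform of $Q$. Then $W'$ is $\frac14$-lc, $qQ'$ is a nef and big integral divisor, and $qQ'-K_{W'}$ is big. By Theorem \ref{thm:birkar}(3), the ratios of elements of
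\[
H^0(W,mqQ)=H^0(W',mqQ')\subseteq\bK
\]
generate $\bK$. So it suffices to show that this space lies in $\cL(mqs)=\cL(C_0s/2)$.

Let $f$ be a nonzero element, and let $E$ be a prime divisor on $V$. If $E$ is trivial on $\bK$, then $\ord_Ef=0$. Otherwise $\ord_Ef\ge-mq\,k_Ec_E$, where $c_E=\frac1q\lceil q(a^s(u_E)-1)\rceil$ is the coefficient of $u_E$ in $Q$. If $E\not\subseteq\Supp D$, then $c_E\le0$ by \eqref{eq:restrict}. If $E\subseteq\Supp D$, then \eqref{eq:restrict} and (a) give
\[
k_Ec_E\le k_E\,a^s(u_E)-k_E(1-\varepsilon)\le s\ord_ED.
\]
In all cases $\ord_Ef\ge-mqs\ord_ED$, as required.

\emph{Condition} (ii). The divisor
\[
K_{Y_0}+L_0-B_{Y_0}(a^0)=2\big(K_{Y_0}+\tfrac12L_0\big)+N_{Y_0}(a^0)
\]
is big. Hence there are $f\in\bK^*$ and a positive integer $l$ such that
\[
\tfrac1l\,u(f)\ge(1-a^s(u))+(1-a^0(u))
\]
for all prime divisors $u$ on $Y_0$. By \eqref{eq:restrict} we have $k_E(1-a^s(u_E))\ge-s\ord_ED$. So the divisor $G:=D+\frac1{ls}\Div_V(f)$ satisfies
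\[
\ord_EG\ge\frac{k_E(1-a^0(u_E))}{s}\ge0
\]
for every prime divisor $E$ on $V$ that is nontrivial on $\bK$. Along the other prime divisors, $G$ agrees with $D$. Thus $G$ is effective.

Now let $E$ be a prime divisor over $V$ that is nontrivial on $\bK$. If $A_{V,\Delta}(E)\ge\varepsilon$, there is nothing to prove. Otherwise $E$ lies on $V$ by \eqref{eq:onV}, and $a^0(u_E)<\frac12$ by \eqref{eq:restrict}. Hence $T_D(E)\ge\ord_EG\ge1/(2s)$. By (b),
\[
a_V^{s/2}(E)\ge\tfrac s2\ord_ED\ge\tfrac s2\,\varepsilon\,T_D(E)\ge\varepsilon/4.\qedhere
\]
\end{proof}

\subsection{Construction of the tower}

For a stage whose field has transcendence degree $e$, we put
\[
\nu:=\sigma^{-e}\vol(a^\sigma).
\]

\begin{prop}\label{prop:step}
For every $\delta>0$ there are $\delta'>0$ and $C$, depending only on $d,\varepsilon,\delta$, with the following property. Given a $\delta$-stage $(\bK,\sigma,a^s)$ with invariants $e$ and $\nu$, there are a scale $\sigma'\le\sigma$ at which $\bK$ is captured and a subfield $\bK'\subset\bK$ of transcendence degree $e'<e$ such that
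\[
\nu\le C\,\nu'\,(\sigma')^{-(e-e')}.
\]
Here either $\bK'=\bk$ and $\nu'=1$, or $\nu'$ is the invariant of a $\delta'$-stage with field $\bK'$ and scale $\sigma'$.
\end{prop}

\begin{proof}
Choose $s\in\{\sigma,\sigma/2,\sigma/4,\dots\}$ such that $\bK$ is captured at scale $s$ but not at scale $s/2$. Let $\pi\colon Y\to Z$ be the Mori fiber space given by Proposition \ref{prop:dichotomy}(2). Set $\sigma':=s$ and $\bK':=\bk(Z)$.

A general fiber $F$ is a $\frac12$-lc Fano variety. By Theorem \ref{thm:birkar}(1), it has a very ample divisor $A$ such that $A+3K_F$ is ample and $A^{\dim F}\le\kappa$, for an integer $\kappa=\kappa(d)$. The divisor
\[
N_Y(a^s)-N_Y(a^0)=\sum_{u\subset Y}(a^s(u)-a^0(u))\,u
\]
is effective. Its restriction to $F$ has $A$-degree at most $\kappa$, because $N_Y(a^0)|_F$ and $A-N_Y(a^s)|_F$ are big. So its horizontal coefficients are at most $\kappa$. Put $\rho:=\varepsilon/\kappa$ and
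\[
b^t:=(1-\rho)a^0+\rho a^t\qquad(0\le t\le s).
\]
These are Fano functions with $\rho a^t\le b^t\le a^t$. Since $Y$ is admissible, $b^t(u)\le1$ for every horizontal prime divisor $u$ on $Y$. So each $b^t$ is adapted to $\pi$.

As $\bK$ is captured at scale $s$, condition (S3) gives $a^s(u)\ge\delta$ for all primitive $u$. Hence $b^s(u)\ge\rho\delta$, and Proposition \ref{prop:volume} applies to $b^s$. Using the concavity in (S1) and \eqref{eq:concave}, we obtain
\[
\nu\le s^{-e}\vol(a^s)\le(\rho s)^{-e}\vol(b^s)\le C\,s^{-e}\vol(\pi_*b^s).
\]
This is the required inequality. It remains to check, when $\dim Z>0$, that the Fano functions $\pi_*b^t$ define a stage on $\bK'$.

The field $\bK'$ is captured at scale $s$ because $\bK$ is. An infimum of nondecreasing concave functions is nondecreasing and concave, and
\begin{equation}\label{eq:mono}
\pi_*b^t(u|_{\bK'})\le b^t(u)\le a^t(u)
\end{equation}
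whenever $u|_{\bK'}$ is nontrivial. This gives (S1). Every prime divisor on $Z$ is dominated by a prime divisor on $Y$, so $Z$ is admissible by \eqref{eq:mono}. This gives (S2). Finally, let $u'$ be a primitive valuation of $\bK'$, and suppose that $a_V^t\ge\varepsilon/4$ on all primitive valuations of $\bk(V)$ over $u'$. By (S3) for the given stage, $b^t(u)\ge\rho\delta$ for every primitive valuation $u$ of $\bK$ over $u'$. Proposition \ref{prop:sing} then gives $\pi_*b^t(u')\ge\delta'$, which is (S3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Choose algebraically independent functions $f_i\in\cL(\lambda_i)$. Their monomials are linearly independent, so
\begin{equation}\label{eq:monomials}
\dim\cL(\lambda)\ge\#\Big\{j\in\bZ_{\ge0}^d\ \Big|\ \sum_ij_i\lambda_i\le\lambda\Big\}\ge d^{-d}\prod_i\max\{1,\lambda/\lambda_i\}.
\end{equation}
This is the lower bound in (2). Letting $\lambda\to\infty$ in the first inequality gives the lower bound in (1).

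For the upper bound in (1), note that $\bk(V)$ is captured at every sufficiently large scale $\sigma_0$. Indeed, (i) holds because $D$ is big. Condition (ii) holds because only finitely many $E$ have $A_{V,\Delta}(E)<\varepsilon$, and they satisfy $\ord_ED>0$ by (b). By (a), the model $V$ is admissible. So $(\bk(V),\sigma_0,a_V^s)$ is an $\varepsilon/4$-stage, and its invariant is at least $\vol(D)$.

Apply Proposition \ref{prop:step} at most $d$ times. We obtain fields
\[
\bk(V)=\bK_0\supset\bK_1\supset\dots\supset\bK_l=\bk
\]
of transcendence degrees $d=e_0>\dots>e_l=0$, and scales $\sigma_1\ge\dots\ge\sigma_l$, such that $\bK_{j-1}$ is captured at scale $\sigma_j$ and
\begin{equation}\label{eq:tower}
\vol(D)\le C_1\prod_{j=1}^l\sigma_j^{-(e_{j-1}-e_j)},\qquad C_1=C_1(d,\varepsilon).
\end{equation}
Since $\bK_{j-1}$ is captured at scale $\sigma_j$, we have $\lambda_i\le C_0\sigma_j$ for $e_j<i\le e_{j-1}$. Together with \eqref{eq:tower}, this proves (1).

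Using the same bounds for $i<d$ only, we get
\[
1\le\vol(D)\lambda_1\cdots\lambda_d\le C_1C_0^{d-1}\lambda_d/\sigma_1.
\]
As $\cL(C_0\sigma_1)$ generates $\bk(V)$, this proves (3).

It remains to prove the upper bound in (2). Let $U:=\cL(\lambda)$ and $h:=\dim U$, and let $k$ be the number of indices $i$ with $\lambda_i\le\lambda$. If $k=0$, then $h=1$. Otherwise $U$ maps $V$ to a nondegenerate subvariety of $\mathbb P^{h-1}$ of dimension $k$, whose degree $p$ is at least $h-k$. The span $U^j$ of the $j$-fold products has dimension $pj^k/k!+o(j^k)$. The field $\bk(U)$ is algebraic over $\bk(f_1,\dots,f_k)$, so $f_{k+1},\dots,f_d$ are algebraically independent over it. Therefore $\cL(\Lambda)$ contains the direct sum of the spaces
\[
U^{\lfloor(\Lambda-\sum_{i>k}j_i\lambda_i)/\lambda\rfloor}\cdot\prod_{i>k}f_i^{j_i},\qquad\sum_{i>k}j_i\lambda_i\le\Lambda.
\]
Letting $\Lambda\to\infty$ gives $\vol(D)\ge p\,\lambda^{-k}\prod_{i>k}\lambda_i^{-1}$. By (1), we conclude that $h\le k+C\prod_{i\le k}(\lambda/\lambda_i)$.
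\end{proof}

\section{Log Fano cones and local volumes}

\subsection{Cones of bounded index}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
If $n=1$, then $X=\bA^1$ and the statement is clear. Let $n\ge2$. We may replace $\xi$ by a nearby rational Reeb vector, so that the volume ratio and the weights of all homogeneous functions change by a factor of at most $2$. This only affects the constants. The statement is invariant under rescaling $\xi$, so we may assume that $\xi$ is primitive and integral.

We use the notation of Section \ref{ss:orbifold}. By \eqref{eq:alpha}, we have $\alpha(V_\infty,\Delta_\infty)\ge\alpha_0$ for a rational number $\alpha_0=\alpha_0(n,\theta)>0$. In view of \eqref{eq:sections}, it is enough to verify the hypotheses of Theorem \ref{thm:global} for
\[
\big(\oX,\ \Delta':=\oDelta+\tfrac12V_\infty\big),\qquad D=V_\infty,\qquad\varepsilon=\min\Big\{\frac12,\frac1r,\frac{\alpha_0}{1+\alpha_0}\Big\}.
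\]
The pair is log Fano, and (a) is clear.

For (b), put $B:=\oDelta+(1+\beta)V_\infty$, so that $K_{\oX}+B\sim_\bQ0$. A graded invertible $R$-module is free, so $r(K_X+\Delta)\sim0$. Hence $r(K_{\oX}+B)$ differs from a principal divisor by a multiple of $V_\infty$. This multiple is zero because $V_\infty$ is ample. It follows that $A_{\oX,B}(E)\in\frac1r\bZ$ for every prime divisor $E$ over $\oX$.

Suppose that $A_{\oX,\Delta'}(E)<\varepsilon$. Since $B\ge\Delta'$, this forces $A_{\oX,B}(E)\le0$, that is,
\begin{equation}\label{eq:index}
A_{\oX,\oDelta+V_\infty}(E)\le\beta\ord_EV_\infty.
\end{equation}
As $(X,\Delta)$ is klt, the center of $E$ lies in $V_\infty$. Let $0\le G\sim_\bQ V_\infty$, and write $G=tV_\infty+G'$ with $V_\infty\not\subseteq\Supp G'$. Then $0\le t\le1$ and
\[
\beta G'|_{V_\infty}\sim_\bQ-(1-t)(K_{V_\infty}+\Delta_\infty).
\]
By inversion of adjunction \cite{Kaw07}, the pair $(\oX,\oDelta+V_\infty+\alpha_0\beta G')$ is lc near $V_\infty$. With \eqref{eq:index}, this gives $\alpha_0\ord_EG'\le\ord_EV_\infty$. Hence $T_D(E)\le(1+\alpha_0^{-1})\ord_ED$, which is (b).
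\end{proof}

\begin{expl}\label{ex:sharp}
The quotient $\bA^2/\frac1m(1,1)$ with $\xi=(1,1)$ is K-semistable. It has $w_1=w_2=m$ and $\vol(\xi)=1/m$, so $\vol(\xi)w_1w_2=m$. Thus Theorem \ref{thm:cone} needs the bound on the index. The maximal ideal shows the same for Theorem \ref{thm:local}(2), since $\lct(\fm_x)^2=4/m^2$ and the local volume is $4/m$.

For odd $m\ge3$, the quotient $\bA^3/\frac1m(1,1,-2)$ is Gorenstein. For $\xi=(1,1,M)$ with $M>m$, we have $w_1=w_2=m$, $w_3=M+2$ and $\vol(\xi)=1/(mM)$. Thus the bound on the volume ratio is needed as well.
\end{expl}

\subsection{Cones of arbitrary index}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
Let $m$ be the Cartier index of the Weil divisor $r(K_X+\Delta)$. Choosing $K_X$ to be $\bT$-invariant, we can write $mr(K_X+\Delta)=\Div(g)$ for a homogeneous rational function $g$. Let $\widetilde X=\Spec(\widetilde R)$ be the normalization of $X$ in $\bk(X)(g^{1/m})$, and let $\widetilde\Delta$ be the pullback of $\Delta$. This is the index one cover of $r(K_X+\Delta)$. It is a quasi-\'etale $\mu_m$-cover with a single point $\widetilde x$ over $x$, the pair $(\widetilde X,\widetilde\Delta)$ is klt, and $r(K_{\widetilde X}+\widetilde\Delta)$ is Cartier.

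A finite cover of $\bT$ acts on $\widetilde X$ and commutes with $\mu_m$, and $\xi$ lifts to a Reeb vector $\widetilde\xi$. The valuations $\wt_{\widetilde\xi}$ and $\wt_\xi$ have the same log discrepancy, and $\vol(\widetilde\xi)=m\vol(\xi)$. The finite degree formula for crepant Galois covers \cite[Theorem 1.3]{XZ21} gives $\hvol(\widetilde x,\widetilde X,\widetilde\Delta)=m\,\hvol(x,X,\Delta)$. So the volume ratio is unchanged, and Theorem \ref{thm:cone} applies to the cover.

Let $w_i$ be the successive weights of $\widetilde R$. Each $\widetilde R_{\le\lambda}$ is spanned by simultaneous eigenvectors of the torus and $\mu_m$. So we can choose algebraically independent simultaneous eigenvectors $f_1,\dots,f_n$ of weights $w_1,\dots,w_n$. The inclusion
\[
S:=\bk[f_1,\dots,f_n]^{\mu_m}\subseteq\widetilde R^{\mu_m}=R
\]
defines an equivariant dominant morphism $\varphi\colon X\to\bA^n/\mu_m$, and $\xi'$ gives the $i$-th coordinate the weight $w_i$. By Theorem \ref{thm:cone}(1),
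\[
\vol(\xi')\ge\frac1{m\,w_1\cdots w_n}\ge\frac{\vol(\widetilde\xi)}{Cm}=\frac{\vol(\xi)}C.
\]
Finally, $R$ contains $\deg\varphi$ homogeneous elements that are linearly independent over $S$. Counting dimensions in the free submodule they generate gives $\vol(\xi)\ge\deg\varphi\cdot\vol(\xi')$.
\end{proof}

\subsection{Klt singularities and Fano varieties}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Shrinking $X$, we may assume that $r(K_X+\Delta)\sim0$. Let $v$ be the minimizer, normalized by $A_{X,\Delta}(v)=1$, so that $\vol(v)=\hvol(x,X,\Delta)$. Put $R:=\gr_v\cO_{X,x}$, and let $(\mathcal X,\mathcal D)\to\bA^1$ be a special degeneration to the cone $(X_0=\Spec(R),\Delta_0;\xi_v)$ of Theorem \ref{thm:minimizer}(1). The divisor $r(K_{\mathcal X}+\mathcal D)$ is linearly trivial away from $X_0$, and $X_0$ is a principal prime divisor. So it is linearly trivial, and $r(K_{X_0}+\Delta_0)\sim0$ by adjunction. Thus Theorem \ref{thm:cone} applies to $R$ with $\theta=1$, and $\vol(\xi_v)=\vol(v)$.

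Choose algebraically independent homogeneous elements of $R$ of weights $w_1,\dots,w_n$, and lift them to $f_i\in\fm_x$ with $v(f_i)=w_i$. By Theorem \ref{thm:minimizer}(2),
\[
c/w_i\le\lct_x(X,\Delta;f_i)\le1/w_i.
\]
So (1) follows from Theorem \ref{thm:cone}(1).

For (2), apply Theorem \ref{thm:minimizer}(2) to an element of $\fa$ of minimal valuation. This gives $\lct(X,\Delta;\fa)\ge c/v(\fa)$. On the other hand, for $\lambda=v(\fa)/2$, Theorem \ref{thm:cone} gives
\[
\ell(\cO_{X,x}/\fa)\ge\dim R_{\le\lambda}\ge\frac{\lambda^n}{C\,w_1\cdots w_n}\ge\frac{\lambda^n\vol(v)}{C^2}.
\]
Combining the two estimates proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
By \cite[Theorem 1.7]{Bir19}, there are $N=N(d)$ and an lc pair $(V,B)$ with $N(K_V+B)\sim0$. We apply Theorem \ref{thm:global} with $\Delta=\frac12B$, $D=B$ and $\varepsilon=\min\{\frac1{2N},\alpha_0\}$. Condition (a) is clear. If $A_{V,\Delta}(E)<\varepsilon$, then $A_{V,B}(E)=0$, so
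\[
\ord_EB=A_V(E)\ge\alpha_0T_B(E).
\]
This is (b). If $N$ divides $m$, then $\cL(m)\cong H^0(V,-mK_V)$, and the lower bound for $h^0$ follows from Theorem \ref{thm:global}(1) and (2). The coefficients of $B$ are at most $1$, so all $\lambda_i\ge1$. Hence $\lambda_d\le C/(-K_V)^d$, and birationality follows from Theorem \ref{thm:global}(3).
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AI20]{AI20} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017), 743--841.

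\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019), 345--463.

\bibitem[Bir21]{Bir21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[Bir23a]{Bir23a} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 47--105.

\bibitem[Bir23b]{Bir23b} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BL21]{BL21} H. Blum and Y. Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021), 1225--1256.

\bibitem[dFEM04]{dFEM04} T. de Fernex, L. Ein and M. Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.

\bibitem[FFG26]{FFG26} \emph{Boundedness of Fano fibration germs}, arXiv:2612.45932.

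\bibitem[Fil20]{Fil20} S. Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020), 1187--1221.

\bibitem[Hen02]{Hen02} M. Henk, \emph{Successive minima and lattice points}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{70} (2002), 377--384.

\bibitem[HLQ24]{HLQ24} J. Han, J. Liu and L. Qi, \emph{ACC for local volumes}, preprint, 2024.

\bibitem[Jia20]{Jia20} C. Jiang, \emph{Boundedness of $\bQ$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1235--1248.

\bibitem[Kaw07]{Kaw07} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Li18]{Li18} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018), 491--513.

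\bibitem[Liu18]{Liu18} Y. Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. \textbf{154} (2018), 1131--1158.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Uniform Cartier sections for Fano type contractions}, preprint, 2026, github.com/openai/math.

\bibitem[PS09]{PS09} Yu. G. Prokhorov and V. V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009), 151--199.

\bibitem[XZ21]{XZ21} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem[XZ24]{XZ24} C. Xu and Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv preprint, April 2024.

\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem[XZ26]{XZ26} C. Xu and Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

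\bibitem[Zhu24]{Zhu24} Z. Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components}, J. Algebraic Geom. \textbf{33} (2024).

\end{thebibliography}

\end{document}
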